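# Decay of longitudinal correlations in classical $O(N)$ vector models at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the decay of correlations in the direction of the spontaneous magnetization for classical $O(N)$ vector models, with $N\ge2$ and $d\ge3$. At low temperature $T$, the truncated longitudinal two-point function equals $\frac{N-1}{2}T^2G(0,x)^2$, where $G$ is the lattice Green's function, up to a factor that tends to $1$ as $T\to0$, uniformly in $x$. In particular, it is of exact order $|x|^{-2(d-2)}$. We also prove that correlations of rotation invariant observables are $O(|x|^{-2d+\epsilon})$, and that the ergodic Gibbs states form a single orbit of $O(N)$. The proof is an induction on scales in which reflection positivity controls all the errors. It involves no effective actions and no cluster expansions.

## 1. Introduction

Since the 1976 work of Fröhlich, Simon and Spencer [FSS], classical $O(N)$ vector models in dimension $d\ge3$ have been known to be magnetized at low temperature. Spin wave theory makes two predictions about this phase. The components of the spin orthogonal to the magnetization should behave as massless free fields, with correlations of order $|x|^{2-d}$. The parallel component should have no slow fluctuations of its own: since the coarse-grained spin has an essentially fixed length, this component should follow the square of the transverse field, and its truncated correlation should be of order $|x|^{-2(d-2)}$ [PP]. In this paper we prove the second prediction at low temperature, for every $N\ge2$ and $d\ge3$.

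Let us recall what was known. For $N=2,3$, Dunlop and Newman [DN] bounded the longitudinal correlation from below by the square of the transverse one. For $N=2$, Bricmont, Fontaine, Lebowitz, Lieb and Spencer [BFLLS] obtained an upper bound of order $|x|^{2-d}$. Building on Balaban's renormalization group [B], Balaban and O'Carroll [BO] found the asymptotics of the transverse correlation, and bounded the longitudinal one by $|x|^{2-d-\rho}$ for some $\rho>0$. For the Villain model, where abelian duality is available, Dario and Wu [DW] obtained the predicted decay in $d=3$ up to a logarithmic correction.

Giuliani and Ott [GO] used the infrared bound and integration by parts to prove that the low temperature series of every local correlation is asymptotic. Their method gives no information at large distances. They asked whether reflection positivity could be used within a multiscale scheme, in order to reach the decay exponents and to simplify the treatment of large fields.

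We give such a scheme. The main difficulty is to exclude slow modes other than the spin waves, which no finite order of perturbation theory can do. We observe the directions of the block spins at a given scale, with a small noise, and prove by induction that, given these observations, the system mixes on that scale. At every scale, integration by parts shows that the observations are almost Gaussian, with the *bare* stiffness. There is therefore no running coupling to follow. All the errors, large fields included, are measured in one seminorm built from Gaussian domination.

Several ingredients are classical. Noisy block spins are those of the Gaussian renormalization transformations used in [B]. The integration by parts is a local Ward identity in the sense of [AS], used as in Stein's method. The inductive hypothesis is modelled on the finite-size mixing conditions of [DS, MO]. The exchange of two independent copies goes back to van den Berg [vdB]; see also [Sh].

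### 1.1. Definition of the model and Gaussian domination

Fix $d\ge3$ and $N\ge2$, and let $T=1/\beta$. The spins $S_x\in\mathbb S^{N-1}$, $x\in\mathbb Z^d$, have formal weight $\exp(-\frac\beta2\sum_{xy}|S_x-S_y|^2)$, where the sum is over nearest neighbour edges.

We use the state $\mu=\langle\cdot\rangle$ of [GO]. It is obtained from the torus measures with a field $h$ along $e_N$, by taking a limit point first in the volume and then as $h\searrow0$ along points of differentiability of the pressure. It is a Gibbs measure, invariant under the lattice symmetries and under the group $O(N-1)$ fixing $e_N$. Let $m=\langle S_0^N\rangle\ge0$ and $G=(-\Delta)^{-1}$. By [GO, Proposition 1.2], for finitely supported $f$,
$$
\big\langle e^{\sum_x f(x)\cdot(S_x-me_N)}\big\rangle\le e^{T(f,Gf)/2},\qquad m^2\ge1-NT\,G(0,0).\tag{1.1}
$$

We also need the following variant of Gaussian domination [FSS, FILS], proved in Appendix A.

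**Proposition 1.1.** *Attach to each oriented edge an isometry $g_{xy}$ of $\mathbb R^N$, equal to the identity for all but finitely many edges, and let*
$$
W_g=\exp\Big(\frac\beta2\sum_{xy}\big(|S_x-S_y|^2-|S_x-g_{xy}S_y|^2\big)\Big).
$$
*Then $\langle W_g\rangle\le1$.*

### 1.2. Main results

**Theorem 1.2.** *For every $\epsilon>0$ there is $T_0>0$ such that, for all $T\le T_0$ and all $x\in\mathbb Z^d$,*
$$
1-\epsilon\ \le\ \frac{\langle S_0^NS_x^N\rangle-m^2}{\frac{N-1}{2}\,T^2\,G(0,x)^2}\ \le\ 1+\epsilon .
$$

In particular, the longitudinal susceptibility of a box of side $L$ is of order $T^2L$ if $d=3$, of order $T^2\log L$ if $d=4$, and of order $T^2$ if $d\ge5$. We do not prove that the ratio in Theorem 1.2 has a limit as $|x|\to\infty$ at fixed $T$.

The theorem is deduced from a mixing property. Call an observable *invariant* if it is unchanged by the global action of $O(N)$, and let $\Lambda_R=[-R,R)^d\cap\mathbb Z^d$.

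**Theorem 1.3.** *For every $\epsilon>0$ there are $T_0>0$ and $C<\infty$ such that, for $T\le T_0$, $R\ge r\ge1$, and every invariant function $F$ of the spins in $\Lambda_r$,*
$$
\big\|\mu(F\,|\,S_{\Lambda_R^c})-\langle F\rangle\big\|_{L^2(\mu)}\le C\,(r/R)^{d-\epsilon}\,\|F\|_{L^4(\mu)} .
$$

By the Markov property, the covariance of two bounded invariant local observables at distance $|x|$ is then $O(|x|^{-2d+2\epsilon})$. Spin wave theory predicts $|x|^{-2d}$ for the energy. In particular, the energy correlations are summable.

The same proof identifies the pure phases. For $N=2$, a result of this type follows from correlation inequalities [FP].

**Theorem 1.4.** *If $T$ is small enough, any two ergodic translation invariant Gibbs measures differ by an element of $O(N)$. The state $\mu$ does not depend on the limit points chosen in its construction.*

### 1.3. Organization of the paper

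Section 2 collects the notations. In Section 3 we introduce the seminorm and derive the a priori bounds. In Section 4 we use integration by parts to compute the conditional law of the block spins. Section 5 contains the induction on scales. Theorems 1.3 and 1.4 are proved in Section 6, and Theorem 1.2 in Section 7. Appendix A contains the arguments based on reflection positivity, and Appendix B three estimates for lattice operators.

## 2. Notations

For $\Lambda\subset\mathbb Z^d$, let $\Lambda^+$ be the set of sites within sup-distance $1$ of $\Lambda$. A *region* is a cube, or an annulus $\Lambda_R\setminus\Lambda_{R'}$ with $R\ge2R'$. Its boundary $\partial\Lambda$ is the outer component of $\Lambda^+\setminus\Lambda$. Each edge has a fixed orientation, $\nabla_{xy}u=u_y-u_x$, and $|\nabla u|_\Lambda$ is the $\ell^2$ norm of $\nabla u$ over the edges of $\Lambda^+$. The average of $u$ over a set $Q$ is written $u_Q$, or $\bar S_Q$ in the case of the spins. We write $\hat v=v/|v|$ and $\hat S_Q=\bar S_Q/|\bar S_Q|$. For a unit vector $e$, $P_e$ is the projection on $e^\perp$.

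The Gibbs measure in $D$ with boundary condition $\omega$ is $\mu_D^\omega$. The total variation distance, with values in $[0,1]$, is $\mathrm{TV}$, and $\mathrm{TV}_B$ refers to the marginals on $B$. We let $\mathrm{Hel}(\nu,\nu')=1-\int\sqrt{d\nu\,d\nu'}$. This quantity is jointly convex, does not increase when taking marginals, and is at most $\mathrm{TV}$; its square root is a distance.

Let $M$ be a large multiple of $16$. An *$n$-cube* is a set $M^nx+[0,M^n)^d$ with $x\in\mathbb Z^d$. If $b$ is an $n$-cube, $b^*$ is the union of $b$ and the $3^d-1$ $n$-cubes around it. To each $n$-cube $q$ we attach an independent standard Gaussian vector $\zeta_q\in\mathbb R^N$ and the *observation*
$$
Y_q=\hat S_q+\sigma_n\zeta_q,\qquad \sigma_n^2=TM^{n(2-d)} .
$$
If $D$ is a union of $n$-cubes, $\mu_D^{\omega,y}$ is $\mu_D^\omega$ conditioned on $Y_q=y_q$ for all $n$-cubes $q\subset D$. Its density with respect to $\mu_D^\omega$ is proportional to $\prod_q\exp(-|y_q-\hat S_q|^2/2\sigma_n^2)$. It therefore has the Markov property for unions of $n$-cubes.

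Constants $C,c>0$ depend only on $d$ and $N$, unless stated otherwise. The symbol $o(1)$ denotes a quantity that tends to $0$ as $T\to0$, with $M$ and the other auxiliary parameters fixed, *uniformly in the scale, the domain and the boundary condition*.

## 3. Applications of Gaussian domination

### 3.1. A seminorm for the errors

Let $\mathbb E_\Lambda$ denote expectation with respect to $\mu_\Lambda^\omega$ and the noise, viewed as a function of $\omega$. Let $\mathcal W_\Lambda$ be the set of averages, with respect to probability measures, of the functions $W_g$ with $g$ trivial outside the edges of $\Lambda^+$.

**Definition 3.1.** Let $X\ge0$ depend on the spins in $\Lambda^+$ and on the noise of cubes contained in $\Lambda$. We let $[X]_\Lambda$ be the infimum of the numbers $\epsilon$ for which some $W\in\mathcal W_\Lambda$ satisfies
$$
\mathbb E_\Lambda X\le\epsilon\,\mathbb E_\Lambda W\quad\text{for every boundary condition.}
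$$
We omit $\Lambda$ when it is clear, and call $X$ *negligible* if $[X]=o(1)$.

**Lemma 3.2.**

1. *$[\,\cdot\,]_\Lambda$ is monotone, homogeneous and subadditive. Moreover, $[1]\le1$ and $\langle X\rangle\le[X]$.*
2. *$[X]_\Lambda$ does not increase if $\Lambda$ is enlarged, or if $X$ is averaged over global rotations of the spins and the noise. It is unchanged if $X$ is replaced by its conditional expectation given the spins outside $\Lambda$ and any further data in $\Lambda$.*
3. *If the sets $\Lambda_i^+$ are disjoint, then $[\prod_iX_i]_{\cup_i\Lambda_i}\le\prod_i[X_i]_{\Lambda_i}$.*

*Proof.* The first item follows from the convexity of $\mathcal W_\Lambda$ and Proposition 1.1. The second follows from the tower property and the rotation invariance of $\mathcal W_\Lambda$. For the third, the sets $\Lambda_i$ are conditionally independent given their exterior, and a product of functions $W_g$ supported on disjoint sets of edges is again of this form. ∎

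We will often use the following remark. *If $0\le X\le1$, if $[Z]$ is bounded uniformly, and if $X=o(1)$ on $\{Z\le\lambda\}$ for each fixed $\lambda$, then $X$ is negligible.* Indeed, $X\le o(1)+Z/\lambda$.

### 3.2. A priori bounds

For a real function $a$ on the edges of $\Lambda^+$, put
$$
\xi(a)=\sqrt\beta\sum_{xy}a_{xy}(S_y-S_x)\in\mathbb R^N .
$$

**Lemma 3.3.** *If $\mathcal L$ is a linear functional on real functions with $|\mathcal L(u)|\le s|\nabla u|_\Lambda$, then $[\,|\mathcal L(S)|^p\,]_\Lambda\le C_p(s\sqrt T)^p$. In particular, let $\Lambda$ be a region, and let each of $Q,Q'$ be either a cube in $\Lambda^+$ or $\partial\Lambda$, of side at least $r$. Then*
$$
\big[\,|\bar S_Q-\bar S_{Q'}|^p\,\big]_\Lambda\le C_p\,(Tr^{2-d})^{p/2}.\tag{3.1}
$$

*Proof.* We can write $\mathcal L(S)=s\sqrt T\,\xi(a)$ with $\sum a_{xy}^2\le1$. If $g_{xy}$ is the translation by $-\sqrt T a_{xy}v$, then $W_g\ge e^{v\cdot\xi(a)-|v|^2/2}$. This gives the moment bounds, and (3.1) follows from Lemma B.1. ∎

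The next bound controls the nonlinear part of the current. It is the reason for allowing rotations about a point other than the origin in Proposition 1.1.

**Lemma 3.4.** *Let $\Lambda$ be a region, $x_0\in\Lambda^+$ and $\sum a_{xy}^2\le1$. For a unit vector $e$, let*
$$
\mathcal E(a,e)=\sqrt\beta\sum_{xy}a_{xy}\,(S_x-e)\wedge(S_y-e).
$$
*Then $[\,|\mathcal E(a,S_{x_0})|\,]_\Lambda\le C\sqrt T\log\beta$ for $\beta\ge2$.*

*Proof.* Fix a unit vector $e$ and the generator $\Omega$ of the rotations in a coordinate plane. Let $g_{xy}v=e+\exp(\pm a_{xy}\Omega)(v-e)$. Then
$$
\log W_g=\beta\sum_{xy}(S_x-e)\cdot\big(\exp(\pm a_{xy}\Omega)-1\big)(S_y-e)\ \ge\ \pm\sqrt\beta\,\mathcal E_\Omega(a,e)-C\beta V(e),
$$
where $\mathcal E_\Omega$ is the corresponding component of $\mathcal E$, and $V(e)=\sum a_{xy}^2|S_x-e||S_y-e|$.

Let $\overline W\in\mathcal W_\Lambda$ be the average of these $W_g$ over the signs, the planes, and the points $e$ of a $\sqrt T$-net of the sphere with at most $\beta^C$ points. For every $e$ in the net,
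$$
|\mathcal E(a,e)|\le C\sqrt\beta\,V(e)+C\sqrt T\,(\log\beta+\overline W).
$$
Choose for $e$ the point of the net closest to $S_{x_0}$. By (3.1) with $r=1$, we have $[V(e)]\le CT$. Finally, $|\mathcal E(a,S_{x_0})-\mathcal E(a,e)|\le C\sqrt T|\xi(a)|$, and Lemma 3.3 applies. ∎

## 4. Integration by parts

We consider two situations. Each specifies a domain $D$, a space $\Psi$ of real functions, and a $\sigma$-field $\mathcal F$.

* **(a)** $\Lambda$ is a cube and $D\subset\Lambda$. The space $\Psi$ consists of the functions vanishing outside $D$, and $\mathcal F$ is generated by the spins outside $D$.
* **(b)** $D=\Lambda=\Lambda_R\setminus\Lambda_{R'}$ is an annulus. The space $\Psi$ consists of the functions vanishing outside $\Lambda_R$ and constant on $\Lambda_{R'}$. The $\sigma$-field $\mathcal F$ is generated by the spins outside $\Lambda_R$ and the $O(N)$-orbit of the configuration in $\Lambda_{R'}$.

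In both cases, $\mathcal F$-measurable functions are invariant under the maps $S_x\mapsto\exp(\psi_x\Omega)S_x$, for $\psi\in\Psi$ and $\Omega$ antisymmetric. Conditional expectations given $\mathcal F$ are computed from the Gibbs kernels.

We write $S=\phi+H$ on $\Lambda^+$, where $\phi$ is the componentwise orthogonal projection of $S$ on $\Psi$ for the form $|\nabla\cdot|_\Lambda^2$. In case (a), $H$ is the harmonic extension of the boundary condition. We let $\varphi$ be a field with $N$ independent components in $\Psi$, each with density proportional to $\exp(-|\nabla\varphi|_\Lambda^2/2)$.

**Lemma 4.1.** *Let $x_0\in\partial\Lambda$. Let $a_1,\dots,a_k$ be orthonormal functions on the edges of $\Lambda^+$, with $a_i=\nabla\psi_i$ and $\psi_i\in\Psi$ for $i\le k_0$. Write $\xi'=(\xi(a_i))_{i\le k_0}$ and $\xi''=(\xi(a_i))_{i>k_0}$. There is $\mathcal R\ge0$, with $[\mathcal R]_\Lambda\le C_k\sqrt T\log\beta$, such that for all $t=(t',t'')$ with components $t_i\in S_{x_0}^\perp$,*
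$$
\Big|\mathbb E\big[e^{it'\cdot\xi'+it''\cdot\xi''}\big|\mathcal F\big]-e^{-|t'|^2/2}\,\mathbb E\big[e^{it''\cdot\xi''}\big|\mathcal F\big]\Big|\le(1+|t|)^2\,\mathbb E[\mathcal R|\mathcal F].
$$

*Proof.* Let $e=S_{x_0}$, let $w\perp e$ be a unit vector, and let $\Omega=w\otimes e-e\otimes w$, so that $\Omega e=w$. For $i\le k_0$, consider the vector field
$$
\mathcal D=\sqrt T\sum_x\psi_i(x)\,\Omega S_x\cdot\partial_{S_x}.
$$
It preserves the product of the surface measures and the $\sigma$-field $\mathcal F$. Hence $\mathbb E[\mathcal DF|\mathcal F]=\mathbb E[F\,\mathcal D\mathcal H|\mathcal F]$, where $\mathcal H=-\beta\sum S_x\cdot S_y$. A direct computation gives
$$
\mathcal D\mathcal H=-\sqrt\beta\sum_{xy}a_{i,xy}\,S_x\cdot\Omega S_y=w\cdot\xi(a_i)-\mathcal E_\Omega(a_i,e),
$$
$$
\mathcal D\xi(a_j)=\delta_{ij}w+\sum_{xy}a_{i,xy}a_{j,xy}\,\Omega(S_y-e)+\sqrt T\,\Omega\,\xi(\psi_ia_j),
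$$
where $(\psi_ia_j)_{xy}=\psi_i(x)a_{j,xy}$.

Since $\psi_i$ has finite support and unit energy, $|\psi_i|^2\le G(0,0)$. By Lemmas 3.3 and 3.4, the terms other than $w\cdot\xi(a_i)$ and $\delta_{ij}w$ are bounded, uniformly in $w$, by a function $\mathcal R$ with the stated seminorm.

Now take $F=\exp(ist'\cdot\xi'+it''\cdot\xi'')$ and $w=\hat t_i$, multiply by $|t_i|$, and sum over $i\le k_0$. We find that $f(s)=\mathbb E[F|\mathcal F]$ satisfies
$$
|f'(s)+s|t'|^2f(s)|\le C_k(1+|t|)^2\,\mathbb E[\mathcal R|\mathcal F],\qquad 0\le s\le1.
$$
Integrating, and absorbing $C_k$ in $\mathcal R$, gives the claim. ∎

Let $\mathcal Q$ be a family of at most $(10M^2)^d$ $n$-cubes contained in $D$. For a unit vector $e$, let $\gamma_{e,H}$ be the Gaussian law of
$$
\big(e+P_e(H_q+\sqrt T\varphi_q)+\sigma_n\zeta_q\big)_{q\in\mathcal Q},
$$
where $H$ is regarded as a parameter. Its covariance is at least $\sigma_n^2$. Put
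$$
Z=\sqrt\beta\,|S_{x_0}-\bar S_{\partial\Lambda}|+\sigma_n^{-1}\sum_{q\in\mathcal Q}\big(|\bar S_q-\bar S_{\partial\Lambda}|+|\phi_q|\big).
$$
By Lemma 3.3, $[Z]_\Lambda\le C_M$.

On $\{Z\le\lambda\}$ we have $|\bar S_{\partial\Lambda}|\ge1-\lambda\sqrt T$. Consequently, on this event and for fixed $\lambda$,
$$
\hat v=e+P_ev+o(\sigma_n)\quad\text{whenever}\quad |v-\bar S_{\partial\Lambda}|=O(\sigma_n),\ \ |e-\hat S_{\partial\Lambda}|=O(\sigma_n).\tag{4.1}
$$
Applying this to $v=H_q$ shows that the reference direction can be changed:
$$
\text{changing $e$ within this range changes the mean and covariance of $\gamma_{e,H}$ by $o(\sigma_n)$ and $o(\sigma_n^2)$.}\tag{4.2}
$$

**Corollary 4.2.** *With $e=\hat S_{\partial\Lambda}$, there is a negligible function $\tau$ such that*
$$
\mathrm{TV}\big(\mathrm{Law}(Y_{\mathcal Q}|\mathcal F),\ \mathbb E[\gamma_{e,H}|\mathcal F]\big)\le\mathbb E[\tau|\mathcal F].
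$$

*Proof.* The variables $\phi_q/\sigma_n$ have the form $\xi(a)$ with $a\in\nabla\Psi$. The variables $(H_q-\bar S_{\partial\Lambda})/\sigma_n$ have the form $\xi(a)$ with $a\perp\nabla\Psi$. In both cases $\sum a^2\le C$, by Lemma B.1. Apply Lemma 4.1 to orthonormal bases of the two spans.

Fix $\lambda$, and suppose that $\mathbb E[Z|\mathcal F]\le\lambda$ and $\mathbb E[\mathcal R|\mathcal F]\le T^{1/4}$. Then $|e-S_{x_0}|=o(1)$, and the conditional laws of $(P_e\phi_q/\sigma_n,\,P_eH_q/\sigma_n)_{q}$ form a tight family. By Lemma 4.1, they are weakly within $o(1)$ of the product of the law of $(\sqrt TP_e\varphi_q/\sigma_n)_q$ and their second marginal.

By (4.1), $(\hat S_q-e)/\sigma_n=P_e(\phi_q+H_q)/\sigma_n+o(1)$ in conditional probability. Adding the Gaussian noise turns weak convergence into convergence in total variation. So the left side of the claim is $o(1)$ under the two assumptions above. We may therefore take $\tau=o(1)+Z/\lambda+T^{-1/4}\mathcal R$, with $\lambda\to\infty$ slowly enough as $T\to0$. ∎

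## 5. Induction on scales

### 5.1. Exchanging two copies

Let $\Lambda_1,\dots,\Lambda_k$ be finite sets, called *rings*, with the sets $\Lambda_j^+$ disjoint. We assume that each $\Lambda_j$ separates an inner side, containing $\Lambda_1,\dots,\Lambda_{j-1}$, from an outer side, containing the other rings. We also assume that $\Lambda_j$ contains a *layer* $\Sigma_j$ which by itself separates the two sides.

Let $\nu,\nu'$ be two measures with the same Gibbs kernels in $\Lambda_k$ and on its inner side. We allow frozen spins and conditioning on observations, provided that they are the same for both measures, and that rings, layers and sides are unions of the observed cubes. For two configurations $S,S'$, let $\mathsf h_j(S,S')$ be the quantity $\mathrm{Hel}$ between the laws on $\Sigma_j$ conditioned on $S_{\Lambda_j^c}$ and on $S'_{\Lambda_j^c}$.

**Lemma 5.1.** *If $F$ depends on the inner side of $\Lambda_1$, then*
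$$
|\nu(F)-\nu'(F)|\le\nu\otimes\nu'\Big(|F(S)-F(S')|\prod_{j=1}^k2\,\mathsf h_j(S,S')\Big).
$$
*Suppose in addition that there are no frozen spins or observations, and that $F$ is invariant. Then the same bound holds with $\mathsf h_j$ computed from the laws of the orbit of $S_{\Sigma_j}$, given the orbits of the two sides.*

*Proof.* Integrating out $\Lambda_j$ produces a factor $Z_j(o,i)$, where $o$ and $i$ are the configurations on the outer and inner sides. In the weight of the two copies, write
$$
Z_j(o,i)Z_j(o',i')=\min\big\{Z_j(o,i)Z_j(o',i'),\,Z_j(o,i')Z_j(o',i)\big\}+\text{remainder},
$$
and expand the product over $j$.

A term containing the minimum for some $j$ is invariant under exchanging the two copies on the inner side of $\Lambda_j$. This exchange changes the sign of $F(S)-F(S')$, so the term vanishes. Only the product of the remainders survives. The ratio of the $j$-th remainder to $Z_j(o,i)Z_j(o',i')$ is $(1-\varrho_j)_+$, where
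$$
\varrho_j=\frac{Z_j(o,i')Z_j(o',i)}{Z_j(o,i)Z_j(o',i')}.
$$

Since $\Sigma_j$ separates the two sides, $Z_j(o,i)=\int a(o,s)b(s,i)\,ds$, where $s$ is the configuration on $\Sigma_j$. By the Cauchy–Schwarz inequality,
$$
1-\mathsf h_j=\frac{\int\sqrt{a(o,s)b(s,i')}\,\sqrt{a(o',s)b(s,i)}\,ds}{\sqrt{Z_j(o,i)Z_j(o',i')}}\le\sqrt{\varrho_j}.
$$
Thus $(1-\varrho_j)_+\le2\mathsf h_j$.

In the invariant case, rotating the whole inner side of $\Lambda_j$ changes neither $F$ nor any factor other than $Z_j$. We may therefore replace $Z_j(o,i)$ by $\int Z_j(o,gi)\,dg$, where $dg$ is the Haar measure of $O(N)$. This equals $\int\bar a\,\bar b\,ds$, where $\bar a,\bar b$ are the averages of $a,b$ over rotations of $s$. The same argument then applies. ∎

### 5.2. Inductive hypothesis

**Definition 5.2.** We say that $\mathsf M_n$ holds if the following is true. Let $b$ be an $(n+1)$-cube, let $A\subset b^*\setminus b$ be any union of $(n+1)$-cubes, and let $D=b^*\setminus A$. Then there is a function $\delta=\delta_{b,A}\ge0$ of the spins $\omega$ in $(b^*)^+\setminus D$ and of the observations $y$ on the $n$-cubes of $D$, such that $[\delta]_{b^*}\le M^{-d-1}$ and
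$$
\mathrm{TV}_b\big(\mu_D^{\omega,y},\mu_D^{\omega',y}\big)\le\delta(\omega,y)+\delta(\omega',y)\qquad\text{whenever $\omega=\omega'$ on $A$.}
$$

The main result of this section is the following.

**Theorem 5.3.** *If $M$ is large enough and $T\le T_0(M)$, then $\mathsf M_n$ holds for all $n\ge0$.*

We first show that the hypothesis improves itself over a longer distance. Put $J=M/16$.

**Lemma 5.4.** *Assume $\mathsf M_n$, with $M$ large. Let $A$ and $B$ be unions of $(n+1)$-cubes. Let $B'$ be obtained by adding $4J$ layers of such cubes around $B$, and suppose that $B'$ contains at most $(10M)^d$ of them.*

*Then there is a function $\Theta\ge0$ of the spins and of the observations $z$ on the $n$-cubes of $B'\setminus A$, with $[\Theta]_{B'}\le e^{-J}$, such that*
$$
\mathrm{TV}_B(\nu,\nu')\le\nu(\Theta)+\nu'(\Theta)
$$
*whenever $\nu,\nu'$ are mixtures of measures $\mu_{B'\setminus A}^{\omega,z}$ with the same $z$ and the same spins in $A\cap B'$.*

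*Proof.* For $j\le J$, let the ring $\Lambda_j$ consist of the layers numbered $4j-3$, $4j-2$ and $4j-1$, and let $\Sigma_j$ be the middle one. Enumerate the $(n+1)$-cubes $b_1,b_2,\dots$ of $\Sigma_j\setminus A$, and let $A_i=(A\cup b_1\cup\dots\cup b_{i-1})\cap b_i^*$.

Fix two configurations outside $\Lambda_j$, and couple the spins in $b_1,b_2,\dots$ successively. As long as the two copies agree, their conditional laws on $b_i$ are mixtures of measures $\mu^{\cdot,z}_{b_i^*\setminus A_i}$ with boundary conditions that agree on $A_i$. By $\mathsf M_n$, the probability of a first disagreement at $b_i$ is at most the sum of the expectations of $\delta_{b_i,A_i}$ in the two copies. Hence $\mathsf h_j\le X_j(S)+X_j(S')$, where
$$
X_j=\min\Big\{1,\ \mathbb E\Big[\sum_i\delta_{b_i,A_i}\,\Big|\,S_{\Lambda_j^c},\,S_A,\,z\Big]\Big\},\qquad [X_j]_{\Lambda_j}\le\frac{10^d}{M}.
$$

Let $\theta=1/20$. For $X,X'\in[0,1]$ we have $X+X'\le\theta(1+X/\theta)(1+X'/\theta)$ and $(1+X/\theta)^2\le1+3X/\theta^2$. Lemma 5.1 therefore gives the claimed bound with
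$$
\Theta=(2\theta)^J\prod_{j=1}^J(1+3X_j/\theta^2).
$$
By Lemma 3.2, $[\Theta]\le(4\theta)^J\le e^{-J}$ for large $M$. ∎

### 5.3. The Gaussian problem

Let $b,A,D$ be as in Definition 5.2, and put $\ell=M^n$. Let $B'$ be obtained by adding $4J$ layers of $n$-cubes around $b$. Fix an $n$-cube $Q_0\subset b$, and put $e_y=\hat y_{Q_0}$. Let $\mathfrak m=\mathfrak m(\omega,y)$ be the minimizer of
$$
|\nabla u|_{b^*}^2+\ell^{d-2}\sum_{Q\subset D}|u_Q-P_{e_y}y_Q|^2,\qquad u=P_{e_y}\omega\ \text{ outside }D,
$$
where $Q$ runs over the $n$-cubes. This is the mean of the transverse free field, given noisy observations of its averages. Let $n'=\max(n-1,0)$.

**Lemma 5.5.** *There is a function $\delta^{\mathrm G}(\omega,y)$ with $[\delta^{\mathrm G}]_{b^*}\le M^Ce^{-cM}$ such that, if $\omega=\omega'$ on $A$,*
$$
\sigma_{n'}^{-1}\sum_q|\mathfrak m_q(\omega,y)-\mathfrak m_q(\omega',y)|\le\delta^{\mathrm G}(\omega,y)+\delta^{\mathrm G}(\omega',y),
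$$
*where $q$ runs over the $n'$-cubes in $B'\cap D$.*

*Proof.* Let $\Pi$ be the operator that averages over the $n$-cubes of $D$, and let $\mathcal B(u,v)=(\nabla u,\nabla v)+\ell^{-2}(\Pi u,v)$. Let $g_q$ be the function supported in $D$ such that $\mathcal B(v,g_q)=v_q$ for all $v$ supported in $D$. Let $\chi\in[0,1]$ vanish within distance $M\ell/2$ of $b$, equal $1$ outside $b^*$, and have increments at most $C/\ell$.

The functional $\mathcal L_q(u)=-\mathcal B(\chi u,g_q)$ vanishes on functions supported in $D$. It therefore depends only on the values of $u$ outside $D$.

The difference $f=\mathfrak m(\omega,y)-\mathfrak m(\omega',y)$ satisfies $\mathcal B(f,g_q)=0$. Since $f=0$ on $A$, the function $(1-\chi)f$ is supported in $D$. Thus
$$
f_q=\mathcal B((1-\chi)f,g_q)=\mathcal L_q(f)=\mathcal L_q(P_{e_y}\omega)-\mathcal L_q(P_{e_y}\omega').
$$
We take $\delta^{\mathrm G}=\sigma_{n'}^{-1}\sum_q|\mathcal L_q(P_{e_y}\omega)|$. To estimate it, write
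$$
\mathcal L_q(P_{e_y}S)=P_{e_y}\mathcal L_q(S-\bar S_{Q_0})+\mathcal L_q(1)\,P_{e_y}\bar S_{Q_0}.
$$
Since $P_{e_y}y_{Q_0}=0$, we have $|P_{e_y}\bar S_{Q_0}|\le\sigma_n|\zeta_{Q_0}|$. The claim now follows from Lemmas B.2 and 3.3. ∎

### 5.4. The first scale

Let $n=0$, and fix $\lambda$. Suppose that all the boundary spins and all the $y_x$ lie within $\lambda\sqrt T$ of $e_y$. By (3.1), the indicator of the complementary event has seminorm at most $C_M/\lambda$.

The factor $\exp(-\frac\beta2\sum|y_x-S_x|^2)$ confines the spins to a neighbourhood of $e_y$. We use the coordinates $\sqrt\beta P_{e_y}S_x$. By dominated convergence, $\mu_D^{\omega,y}$ is within $o(1)$ in total variation of the Gaussian measure with mean $\sqrt\beta\,\mathfrak m(\omega,y)$ and covariance $(-\Delta_D+1)^{-1}$, where $\Delta_D$ is the Dirichlet Laplacian.

This covariance is bounded below by $c$. By Lemma 5.5, the marginals on $b$ of two such Gaussian measures are at distance at most $C(\delta^{\mathrm G}(\omega,y)+\delta^{\mathrm G}(\omega',y))$. We can therefore take $\delta=C\delta^{\mathrm G}$ plus a negligible function. This proves $\mathsf M_0$ for $M$ large and $T$ small.

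### 5.5. Induction step

Assume $\mathsf M_{n-1}$, and keep the notation of Section 5.3. We write $y$ for the observations on the $n$-cubes of $D$, and $z$ for those on its $(n-1)$-cubes. Below, $\tau_1$ and $\tau_2$ are negligible functions of $\omega$.

**Step 1. The coarse observations are almost a function of the fine ones.** Let $y'_Q$ be the average of $z_q$ over $q\subset Q$, plus an independent centered Gaussian vector of covariance $\sigma_n^2-M^{-d}\sigma_{n-1}^2>0$.

Given the spins, $y$ and $y'$ are Gaussian with the same covariance $\sigma_n^2$. Their means are $\hat S_Q$ and the average of the $\hat S_q$, respectively. By (4.1), these means differ by $o(\sigma_n)$ on $\{Z\le\lambda\}$. Hence, under $\mu_D^\omega$, the laws of $(S,y)$ and $(S,y')$ are at distance at most $\tau_1(\omega)$.

**Step 2. The fine observations are almost Gaussian.** By Corollary 4.2, the law of $z$ is within $\tau_2(\omega)$ of $\gamma^\omega=\gamma_{e,H}$, where $e=\hat S_{\partial b^*}$. Let $\gamma^{\omega,y}$ be the law of $z$ given $y'=y$, when $z$ has law $\gamma^\omega$. Put
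$$
\tilde\mu^{\omega,y}=\int\gamma^{\omega,y}(dz)\,\mu_D^{\omega,z}.
$$
Consider the following procedure: sample $z$ from $\gamma^\omega$, then $y'$ given $z$, then $S$ from $\mu_D^{\omega,z}$. The resulting law of $(S,y')$ is within $\tau_1+\tau_2$ of the true law of $(S,y)$. Under it, the conditional law of $S$ given $y'$ is $\tilde\mu^{\omega,y'}$. Therefore
$$
\delta^{(1)}(\omega,y):=\mathrm{TV}(\mu_D^{\omega,y},\tilde\mu^{\omega,y})\quad\text{satisfies}\quad\mathbb E[\delta^{(1)}|\omega]\le2(\tau_1+\tau_2).
$$
In particular, $\delta^{(1)}$ is negligible.

**Step 3. The fine observations determine the law in $b$.** Apply Lemma 5.4 at level $n-1$, with $B=b$. Coupling the variables $z$ in $B'$ optimally, we get, for $\omega=\omega'$ on $A$,
$$
\mathrm{TV}_b(\tilde\mu^{\omega,y},\tilde\mu^{\omega',y})\le\mathrm{TV}_{B'}(\gamma^{\omega,y},\gamma^{\omega',y})+\delta^{(2)}(\omega,y)+\delta^{(2)}(\omega',y),
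$$
where
$$
\delta^{(2)}(\omega,y)=\int\gamma^{\omega,y}(dz)\,\min\{1,\mu_D^{\omega,z}(\Theta)\}.
$$
By Steps 1 and 2, $\mathbb E[\delta^{(2)}|\omega]\le\mathbb E[\Theta|\omega]+2(\tau_1+\tau_2)$. Thus $[\delta^{(2)}]\le e^{-J}+o(1)$.

**Step 4. The fine observations in $B'$ forget the outer boundary.** Let $\gamma_*^{\omega,y}$ be defined in the same way as $\gamma^{\omega,y}$, with the direction $e_y$ in place of $e$. On the event $\{Z+\sum_Q|\zeta_Q|\le\lambda\}$, all the $y_Q$, and hence $e_y$, are within $O(\sigma_n)$ of $e$. By (4.2), the function $\delta^{(3)}=\mathrm{TV}(\gamma^{\omega,y},\gamma_*^{\omega,y})$ is negligible.

The Gaussian measures $\gamma_*^{\omega,y}$ and $\gamma_*^{\omega',y}$ have the same covariance, which is at least $(1-M^{-2})\sigma_{n-1}^2$. For $q\subset Q$, the mean of $z_q$ is
$$
e_y+\mathfrak m_q+M^{-2}\,(y_Q-e_y-\mathfrak m_Q).
$$
By Lemma 5.5,
$$
\mathrm{TV}_{B'}(\gamma_*^{\omega,y},\gamma_*^{\omega',y})\le C\big(\delta^{\mathrm G}(\omega,y)+\delta^{\mathrm G}(\omega',y)\big).
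$$

The four steps give the inequality required in $\mathsf M_n$, with $\delta=\delta^{(1)}+\delta^{(2)}+\delta^{(3)}+C\delta^{\mathrm G}$. Moreover,
$$
[\delta]_{b^*}\le o(1)+e^{-M/16}+M^Ce^{-cM}\le M^{-d-1},
$$
if we choose first $M$ large and then $T$ small, both independently of $n$. This proves Theorem 5.3. ∎

## 6. Rotation invariant observables

### 6.1. One annulus

Let $p\ge3$ be an integer and $K=M^p$. For $n\ge p$, put $\rho=M^{n+2}$ and
$$
\Lambda=\Lambda_{K\rho}\setminus\Lambda_{\rho/K},\qquad\Sigma=\Lambda_{\rho+M^{n+1}}\setminus\Lambda_\rho .
$$
We use situation (b) of Section 4. Let $\mathsf h(S,S')$ be the invariant version of the quantity in Lemma 5.1, for the ring $\Lambda$ and the layer $\Sigma$.

**Lemma 6.1.** *If $M\ge M_0(p)$ and $T\le T_0(M,p)$, there is an invariant function $\Xi\ge0$ such that*
$$
[\Xi]_\Lambda\le\big(CM^{4d}K^{-2d}\big)^4,\qquad\mathsf h(S,S')\le X(S)+X(S'),
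$$
*where $X=\min\{1,\mathbb E[\Xi|\mathcal F]\}^{1/4}$.*

*Proof.* Apply Lemma 5.4 with $B=\Sigma$ and $A=\emptyset$. The set $B'$ is contained in $\Lambda_{2\rho}\setminus\Lambda_{\rho/2}$. Let $\mathcal Q$ be the family of its $n$-cubes, and let $z=Y_{\mathcal Q}$.

Let $\mathbb P$ and $\mathbb P'$ be the two conditional laws given $\mathcal F$, averaged over global rotations. Then $\mathsf h$ is the quantity $\mathrm{Hel}$ between their marginals on $\Sigma$. Let $\pi,\pi'$ be the corresponding densities of $z$.

By Lemma 5.4, the conditional laws on $\Sigma$ given $z$ are at distance at most $\vartheta(z)+\vartheta'(z)$, where $\vartheta=\min\{1,\mathbb P(\Theta|z)\}$ and $\vartheta'$ is defined similarly. Hence
$$
\mathsf h\le\mathrm{Hel}(\pi,\pi')+\int\sqrt{\pi\pi'}\,(\vartheta+\vartheta')\le5\,\mathrm{Hel}(\pi,\pi')+2\mathbb P(\Theta)+2\mathbb P'(\Theta).\tag{6.1}
$$
In the last step we used $\sqrt{\pi\pi'}\le2\pi+(\sqrt\pi-\sqrt{\pi'})^2$, and the same inequality with $\pi$ and $\pi'$ exchanged.

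Let a bar denote the average over global rotations. The measure $\bar\gamma_0=\bar\gamma_{e,0}$ does not depend on $e$. Fix $q_0\in\mathcal Q$, and let $e'$ be the direction of $H_{q_0}$. By Corollary 4.2 and (4.2),
$$
\mathrm{TV}\big(\pi,\mathbb E[\bar\gamma_{e',H}|\mathcal F]\big)\le\mathbb E[\tau|\mathcal F]
$$
for a negligible function $\tau$.

The measure $\gamma_{e',H}$ is the translate of $\gamma_{e',0}$ by the vector $(P_{e'}(H_q-H_{q_0}))_q$. The length of this vector is at most $\sigma_n\kappa$, where
$$
\kappa^2=\sigma_n^{-2}\sum_{q\in\mathcal Q}|H_q-H_{q_0}|^2 .
$$
The element of $O(N)$ that fixes $e'$ and acts as $-1$ on its orthogonal complement preserves $\gamma_{e',0}$ and reverses the translation. The $\chi^2$ divergence between $\gamma_{e',0}$ and the average of its two opposite translates is at most $\cosh(\kappa^2)-1$. Therefore
$$
\mathrm{Hel}(\bar\gamma_{e',H},\bar\gamma_0)\le C\kappa^4 .
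$$
By convexity, $\mathrm{Hel}(\pi,\bar\gamma_0)\le C\,\mathbb E[\tau+\kappa^4|\mathcal F]$, and the same holds for $\pi'$.

By Lemma 3.2, we may assume that $\tau$ and $\Theta$ are invariant. Then (6.1), the triangle inequality and Jensen's inequality give the bound on $\mathsf h$, with $\Xi=C(\tau+\Theta+\kappa^{16})$.

Finally, $|\nabla H|_\Lambda\le|\nabla S|_\Lambda$ componentwise, and $\mathcal Q$ has at most $CM^{2d}$ elements. By Lemmas B.3 and 3.3, $[\kappa^{16}]\le(CM^{2d}K^{-d})^8$. The terms $[\Theta]\le e^{-M/16}$ and $[\tau]=o(1)$ are smaller than this bound if $M$ is large and $T$ is small. ∎

### 6.2. Proof of Theorem 1.3

Choose $p$ such that $(2dp-4d-1)/(2p+1)>d-\epsilon$. Between $\Lambda_r$ and $\Lambda_R^c$, place annuli as in Lemma 6.1, with successive radii $\rho$ in the ratio $MK^2$. Their number $k$ satisfies
$$
k\ge\frac{\log(R/r)}{\log(MK^2)}-C .
$$
Let $X_j,\Xi_j,\mathcal F_j$ be the corresponding objects.

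Apply Lemma 5.1 to $\mu_{\Lambda_R}^\omega$ and $\mu_{\Lambda_R}^{\omega'}$, with $\omega,\omega'$ sampled independently from $\mu$. By the Jensen and Hölder inequalities,
$$
\big\|\mu(F|S_{\Lambda_R^c})-\langle F\rangle\big\|_2\le2\|F\|_4\,\Big\|\prod_{j=1}^k2\big(X_j(S)+X_j(S')\big)\Big\|_{L^4(\mu\otimes\mu)}.
$$
An invariant function of the spins on one side of the $j$-th annulus is $\mathcal F_j$-measurable. After integrating out the noise, we can therefore remove the conditional expectations one at a time. For every set $I$ of indices, this gives
$$
\Big\langle\prod_{j\in I}X_j^4\Big\rangle\le\Big\langle\prod_{j\in I}\Xi_j\Big\rangle\le\prod_{j\in I}[\Xi_j].
$$
For large $M$, the $L^4$ norm above is thus at most $(M^{4d+1}K^{-2d})^k$. By the choice of $p$, this is at most $C(r/R)^{d-\epsilon}$, with $C$ depending on $\epsilon$. ∎

### 6.3. Proof of Theorem 1.4

Let $\nu$ be a translation invariant Gibbs measure. Let $U\in[0,1]$ be a function of the spins with $[U]_\Lambda\le\epsilon<1$ for some cube $\Lambda$. We claim that
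$$
\nu(U)\le\frac{\log2}{\log(1/\epsilon)}.\tag{6.2}
$$
Fill a large cube $V$ with $k$ disjoint translates of $\Lambda^+$, and let $U_1,\dots,U_k$ be the corresponding translates of $U$. With $t=\log(1/\epsilon)$, Lemma 3.2 gives
$$
\langle e^{t\sum U_i}\rangle\le\Big\langle\prod_i(1+e^tU_i)\Big\rangle\le2^k .
$$
On $V$, the density of $\nu$ with respect to $\mu$ is at most $e^{C\beta|\partial V|}$. By Jensen's inequality, $tk\,\nu(U)\le k\log2+C\beta|\partial V|$. Letting $V$ grow proves (6.2).

Take $p=3$, and apply (6.2) to $U=X^4$ in the cube $\Lambda_{K\rho}$. For large $M$, we obtain $\nu(X)\le1/20$ at every scale. Lemma 5.1 with a single annulus then shows that
$$
|\nu(F)-\nu'(F)|\le1/5
$$
for any two translation invariant Gibbs measures, and every invariant local $F$ with values in $[0,1]$.

If $\nu$ and $\nu'$ are ergodic, they must agree on all invariant local observables. Otherwise, the ergodic theorem would provide an invariant local event whose probability is close to $1$ under $\nu$ and close to $0$ under $\nu'$. By the ergodic decomposition [Ge, Chapter 14], all translation invariant Gibbs measures therefore have the same average over $O(N)$, which we call $\bar\mu$. The uniqueness of this decomposition gives the first statement of the theorem.

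By (1.1), the averages of the spins over large cubes converge to $me_N\ne0$ under $\mu$. Since $\mu$ is $O(N-1)$-invariant, it is the measure $\bar\mu$ conditioned on the direction of the magnetization being $e_N$. This gives the second statement. ∎

## 7. The longitudinal correlation

Put
$$
\Gamma(x)=\langle S_0^NS_x^N\rangle-m^2,\qquad\Gamma_0(x)=\frac{N-1}{2}T^2G(0,x)^2 .
$$
In this section, all norms are taken with respect to $\mu$, and we use Theorem 1.3 with $\epsilon=1/2$.

Fix a large number $L$. If $|x|_\infty<L$, let $r=1$. Otherwise, let $r$ be the power of $2$ such that $Lr\le|x|_\infty<2Lr$. Let $Q$ be a cube of side $r$ containing the origin, and put $\sigma^2=Tr^{2-d}$. Write
$$
\bar S_Q=(u,\,m+v),\qquad u\in\mathbb R^{N-1},\quad v\in\mathbb R,\qquad I=|\bar S_Q|^2 .
$$
Primes denote the same quantities for $Q+x$. By (1.1), $\|u\|_s+\|v\|_s\le C_s\sigma$ for every $s<\infty$. Also, $\Gamma_0(x)\ge c\,\sigma^4L^{4-2d}$.

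### 7.1. Block spins

**Lemma 7.1.** *Uniformly in $x$, we have $|\mathrm{Cov}(v,v')/\Gamma_0(x)-1|\le C/L+o(1)$.*

*Proof.* We start from the identity
$$
2mv=I-m^2-|u|^2-v^2,\tag{7.1}
$$
and treat the terms separately. If $|x|_\infty\ge L$, let $\Lambda$ and $\Lambda'$ be cubes of radius about $|x|_\infty/4$ centered on $Q$ and $Q+x$. For a function $F$ of the spins in $Q$, put $\|F\|_*=\|\mu(F|S_{\Lambda^c})-\langle F\rangle\|_2$, and define $\|F'\|_*$ similarly using $\Lambda'$. The Markov property gives $|\mathrm{Cov}(F,F')|\le\|F\|_*\|F'\|_*$.

*The length of the block spin.* For a dyadic subcube $Q_1\subset Q$ of side $2^{j+1}$, let $O_{Q_1}$ be the average of $|\bar S_{Q_2}-\bar S_{Q_1}|^2$ over its $2^d$ children $Q_2$. Since $|S_x|=1$,
$$
I=1-\sum_{j:\,2^j<r}\ \operatorname*{avg}_{Q_1\text{ of side }2^{j+1}}O_{Q_1}.
$$
Each $O_{Q_1}$ is invariant, and $\|O_{Q_1}\|_4\le CT2^{j(2-d)}$ by (3.1). By Theorem 1.3, the covariances of these variables at a given scale decay with the summable power $2d-1$. Hence
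$$
\|I-\langle I\rangle\|_2\le C\sum_jT2^{j(2-d)}(2^j/r)^{d/2}\le C\sqrt T\,\sigma .\tag{7.2}
$$
Using Theorem 1.3 directly,
$$
\|I\|_*\le C\sum_jT2^{j(2-d)}\big(2^j/(Lr)\big)^{d-1/2}\le C\sigma^2L^{-d+1/2}.\tag{7.3}
$$

*The term $v^2$.* By (7.1) and (7.2), $\|v\|_2\le C\sqrt T\sigma$. Interpolating with $\|v\|_8\le C\sigma$, we obtain $\|v^2\|_2=o(\sigma^2)$.

*The term $|u|^2$.* Apply Lemma 4.1 in situation (a), with $D=\Lambda$. Then $u=P_{e_N}\phi_Q+P_{e_N}H_Q$. By (1.1), $S_{x_0}=e_N+o(1)$ in probability. By Lemma 3.3, all the moments of $\phi_Q/\sigma$ are bounded. Thus, in every $L^s$, the conditional mean of $P_{e_N}\phi_Q$ is $o(\sigma)$, and its conditional second moment is a constant plus $o(\sigma^2)$.

The variable $H_Q$ is an average of the boundary spins with respect to a harmonic measure $\pi$, which satisfies $(\pi,G\pi)\le C(Lr)^{2-d}$. By (1.1), $\|P_{e_N}H_Q\|_4^2\le C\sigma^2L^{2-d}$. It follows that
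$$
\big\|\,|u|^2\big\|_*\le\big(CL^{2-d}+o(1)\big)\sigma^2 .\tag{7.4}
$$

Now apply Lemma 4.1 in a cube that contains both $Q$ and $Q+x$, and let this cube grow to $\mathbb Z^d$. The error in the lemma is uniform in the cube, and the transverse harmonic parts tend to zero by (1.1). Hence $(u,u')/\sigma$ is asymptotically Gaussian as $T\to0$, with the covariance of the free field, uniformly in $x$. The moment bounds allow us to apply Wick's formula:
$$
\mathrm{Cov}(|u|^2,|u'|^2)=2(N-1)T^2\,\overline G^{\,2}+o(\sigma^4).\tag{7.5}
$$
Here $\overline G$ is the average of $G$ over $Q\times(Q+x)$, and $\overline G=G(0,x)(1+O(1/L))$.

We insert (7.3)–(7.5) in (7.1). If $|x|_\infty\ge L$, we obtain
$$
4m^2\,\mathrm{Cov}(v,v')=2(N-1)T^2\overline G^{\,2}+O\big(\sigma^4L^{4-2d}L^{-3/2}\big)+o(\sigma^4).
$$
If $|x|_\infty<L$, then $I=1$, and the same formula holds without the middle term. Since $m=1-o(1)$, the lemma follows. ∎

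### 7.2. Proof of Theorem 1.2

It remains to remove the averaging over $Q$. If $|x|_\infty<L$, then $\Gamma(x)=\mathrm{Cov}(v,v')$, and there is nothing to do.

Otherwise, assume by symmetry that $x_1=|x|_\infty$. For $j\ge2$, choose the sign in $\alpha_j=e_1\pm e_j$ so that $\alpha_j\cdot x\ge x_1$, and put $\alpha_1=e_1$. These vectors form a basis of $\mathbb Z^d$. Every point within distance $Cr$ of $x$ can be reached from $x$ in $O(r)$ steps $\pm\alpha_j$. By Lemma A.1,
$$
|\Gamma(x)-\mathrm{Cov}(v,v')|\le\frac CL\max_{c|x|\le|y|\le|x|/2}|\Gamma(y)| .
$$
Let $\mathcal M(R)=\max_{|y|\le R}|\Gamma(y)|/\Gamma_0(y)$. Since $G(0,y)\asymp(1+|y|)^{2-d}$, Lemma 7.1 gives
$$
\Big|\frac{\Gamma(x)}{\Gamma_0(x)}-1\Big|\le\frac CL\big(1+\mathcal M(|x|/2)\big)+o(1).
$$
For $L$ large and $T$ small, induction on $|x|$ shows that $\mathcal M\le2$. The right side is then at most $3C/L+o(1)$, which proves the theorem. ∎

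## Appendix A. Reflection positivity

**Proof of Proposition 1.1.** It suffices to consider a large even torus with a field $h$, and then to pass to the limit. Set $g_{yx}=g_{xy}^{-1}$, and let $Z(g)$ be the partition function with edge weights $\exp(-\frac\beta2|S_x-g_{xy}S_y|^2)$.

Cut the torus into two halves by a plane through midpoints of edges. Write the weights of the crossing edges as Fourier integrals of a Gaussian. The Cauchy–Schwarz inequality gives $Z(g)^2\le Z(g^+)Z(g^-)$, where $g^\pm$ is obtained by reflecting one half of $g$ onto the other. Both $g^+$ and $g^-$ are trivial on the crossing edges, because $|g_{xy}v-g_{xy}v'|=|v-v'|$.

Now maximize $Z$ over the finitely many assignments that use only the given isometries, their inverses and the identity. Choose a maximizer with the fewest nontrivial edges. If it has a nontrivial edge, cut through that edge. Then $g^+$ and $g^-$ are both maximizers, and one of them has fewer nontrivial edges, a contradiction. Hence the trivial assignment is a maximizer. ∎

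**Lemma A.1.** *Let $T$ be small, and let $\alpha$ be one of the vectors $\pm e_i$ or $\pm e_i\pm e_j$. If $|x|$ is large and $\alpha\cdot x\ge|x|_\infty/2$, then*
$$
|\Gamma(x+\alpha)-\Gamma(x)|\le\frac C{|x|}\max_{c|x|\le|y|\le|x|/3}|\Gamma(y)| .
$$

*Proof.* We first show that $\mu$ is reflection positive with respect to every plane $\alpha\cdot y\in\frac12|\alpha|^2\mathbb Z$. The zero field model on a suitable torus is reflection positive with respect to such a plane [FILS]. For $\alpha=e_1-e_2$, for instance, one takes the periods $k(e_1\pm e_2)$ and $ke_j$, $j\ge3$. The infinite volume limits of these measures are translation invariant, $O(N)$-invariant Gibbs measures. By Section 6.3, they equal $\bar\mu=\int g\mu\,dg$. So $\bar\mu$ is reflection positive.

Let $\theta$ be the reflection, and let $F$ be a continuous local function on the positive side. Apply reflection positivity to $F\,f(\bar S_Q)$, where $f$ is continuous and $Q$ is a large cube on the positive side. Letting $Q$ grow and using (1.1), we get
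$$
\int f(m\,ge_N)^2\,(g\mu)(F\,\theta F)\,dg\ge0 .
$$
Concentrating $f$ near $me_N$, and using the $O(N-1)$-invariance of $\mu$, we obtain $\langle F\,\theta F\rangle\ge0$.

Now let $\theta$ be the reflection in the plane $\alpha\cdot y=0$, and put $(F,F')=\langle F\,\theta F'\rangle$. For this form, the translation $\mathsf T$ by $\alpha$ is a symmetric contraction. It is also nonnegative, by reflection positivity in the plane $\alpha\cdot y=-|\alpha|^2/2$.

Let $F_y=S_y^N-m$ and $s=\alpha\cdot x$. Choose a site $a$ with $\alpha\cdot a=\lfloor s/8\rfloor$. Choose an integer $t$ such that $b=\theta a+x-t\alpha$ satisfies $s/8\le\alpha\cdot b<s/8+2$. Then $t\ge c|x|$ and $\Gamma(x)=(F_a,\mathsf T^tF_b)$. By the spectral theorem,
$$
|\Gamma(x+\alpha)-\Gamma(x)|\le t^{-1}(F_a,F_a)^{1/2}(F_b,F_b)^{1/2}=t^{-1}\,\Gamma(a-\theta a)^{1/2}\,\Gamma(b-\theta b)^{1/2}.
$$
The vectors $a-\theta a$ and $b-\theta b$ both have length $s/(4|\alpha|)+O(1)$, which lies between $c|x|$ and $|x|/3$. ∎

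## Appendix B. Gaussian estimates

**Lemma B.1.** *For $\Lambda,Q,Q',r$ as in Lemma 3.3, we have $|u_Q-u_{Q'}|\le Cr^{1-d/2}|\nabla u|_\Lambda$. If $\psi$ has finite support, then $|\psi_Q|\le Cr^{1-d/2}\|\nabla\psi\|_2$.*

*Proof.* The uniform measure $\pi$ on $Q$ satisfies $(\pi,G\pi)\le Cr^{2-d}$, and $|\psi_Q|^2\le(\pi,G\pi)\|\nabla\psi\|_2^2$. This is the second claim. For the first, subtract from $u$ its average over $\Lambda$, and extend it by reflections and a cutoff to a finitely supported function. By the Poincaré inequality, this increases the Dirichlet energy by at most a constant factor. ∎

**Lemma B.2.** *With the notation in the proof of Lemma 5.5,*
$$
|\mathcal L_q(u)|\le M^Ce^{-cM}\big(\ell^{1-d/2}|\nabla u|_{b^*}+|u_{Q_0}|\big).
$$

*Proof.* We use the Combes–Thomas argument [CT]. The Poincaré inequality in each $n$-cube gives $\mathcal B(v,v)\ge c\ell^{-2}\|v\|_2^2$ for $v$ supported in $D$. Let $w=\exp(c_0\operatorname{dist}(\cdot,B')/\ell)$. If $c_0$ is a small constant, it follows that $\mathcal B(wv,w^{-1}v)\ge\frac12\mathcal B(v,v)$.

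Take $v=wg_q$. Since $w=1$ on $q$,
$$
\tfrac12\mathcal B(v,v)\le\mathcal B(w^2g_q,g_q)=v_q\le C|q|^{-1/2}\ell\,\mathcal B(v,v)^{1/2}.
$$
Hence $\mathcal B(v,v)^{1/2}\le M^C\ell^{1-d/2}$. Within distance $2\ell$ of the support of $\chi$, we have $w\ge e^{cM}$. Therefore
$$
|\mathcal B(\chi u,g_q)|\le M^Ce^{-cM}\ell^{1-d/2}\big(|\nabla u|_{b^*}+\ell^{-1}\|u\|_{\ell^2((b^*)^+)}\big).
$$
The Poincaré inequality in $(b^*)^+$ bounds the last term by $M^C(|\nabla u|_{b^*}+\ell^{d/2-1}|u_{Q_0}|)$. ∎

**Lemma B.3.** *Let $\Lambda=\Lambda_{K\rho}\setminus\Lambda_{\rho/K}$ be as in Section 6.1. Let $H$ be a real function orthogonal, for the Dirichlet form, to the space $\Psi$ of situation (b). Then, for $x,x'\in\Lambda_{2\rho}\setminus\Lambda_{\rho/2}$,*
$$
|H_x-H_{x'}|\le CK^{-d/2}\rho^{1-d/2}\,|\nabla H|_\Lambda .
$$

*Proof.* The function $H$ is harmonic in $\Lambda$, and its total flux through the inner boundary vanishes. Put $s=\rho/K$. We may assume that $|\nabla H|_\Lambda=1$, and that $H$ has mean zero on $\Lambda_{4s}\setminus\Lambda_s$.

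Let $\tilde H=\chi H$, where $\chi$ is a smooth cutoff that vanishes on $\Lambda_{2s}$ and equals $1$ outside $\Lambda_{3s}$. By the Poincaré inequality, $\tilde H$ has bounded energy in $\Lambda_{K\rho}$. In this cube, $f=-\Delta\tilde H$ is supported in $\Lambda_{4s}$, has zero sum, and satisfies $\|f\|_2\le C/s$. It follows that $Gf$ has bounded energy, and that
$$
|Gf(x)|\le C\|f\|_1\,s\,\rho^{1-d}\le Cs^{d/2}\rho^{1-d}=CK^{-d/2}\rho^{1-d/2}.
$$
The difference $\tilde H-Gf$ is harmonic in $\Lambda_{K\rho}$ and has bounded energy. By the mean value inequality, its gradient on $\Lambda_{2\rho}$ is at most $C(K\rho)^{-d/2}$. Adding the two contributions proves the lemma. ∎
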